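\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\hypersetup{hidelinks}
\newcommand{\R}{\mathbb R}
\newcommand{\hor}{\bowtie}
\newcommand{\eps}{\varepsilon}
\newcommand{\KC}{\mathsf K}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\newtheorem{maincor}[mainresult]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\title{Locally Compact Groups Quasi-isometric to Horospherical Products of Arbitrary Bushy Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Take finitely many bushy hyperbolic spaces and constrain their Busemann heights to lie in a linear subspace which contains no coordinate axis and lies in no coordinate hyperplane. We prove that a compactly generated locally compact group quasi-isometric to the resulting space is amenable. It acts geometrically on a product of Heintze spaces, regular trees and millefeuille spaces with the same constraint, and its modular function satisfies $\log\Delta=-\sum_i m_i\chi_i$, where the $m_i$ are the growth exponents and $\chi$ is the stable height. Deng and Ni proved this for two homogeneous factors with different exponents. Here the number of factors is arbitrary, and there is no assumption of homogeneity or regular growth. That each factor is quasi-isometric to a homogeneous one is part of the conclusion.
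\end{abstract}

\section{Introduction}
\subsection{The problem and the main theorem}
Which locally compact groups are quasi-isometric to a horospherical product? Deng and Ni \cite[Theorem~A]{DN} answer this for $X\hor Y$ when $X,Y$ are \emph{model spaces}, that is, Heintze spaces, regular metric trees or millefeuille spaces, and their growth exponents differ. Such a group is amenable, it acts geometrically on a product of two model spaces, and $\log\Delta=-(m_X-m_Y)\chi$. The theorem has three restrictions: the exponents are unequal, there are two factors, and the factors are homogeneous. We remove all three.

Let $X_1,\dots,X_n$ be \emph{factors}: bushy proper hyperbolic spaces with Busemann heights $h_i$, as in Definition~\ref{def:factor}. Examples are the model spaces, all pinched Hadamard manifolds of dimension at least two, and all locally finite simplicial trees with valences at least three. Let $A\subset\R^n$ be a linear subspace which \emph{contains no coordinate axis and lies in no coordinate hyperplane}. Put
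\[
 Z=Z_A(X_1,\dots,X_n)=\Big\{x\in\prod_iX_i:\ h(x):=(h_1(x_1),\dots,h_n(x_n))\in A\Big\},
\]
with the metric $\max_i d_i$. The hyperplane $\sum a_i=0$ gives the usual product $X_1\hor\dots\hor X_n$.

The \emph{weights} are the coordinate functions $\alpha_i\in A^*$. If $\alpha_1=\lambda\alpha_2$ with $\lambda>0$, the fibre product $\{h_1=\lambda h_2\}\subset X_1\times X_2$ is itself a factor for the length metric of $\max(d_1,\lambda d_2)$. We merge such factors, and assume from now on that no weight is a positive multiple of another.

Let $\varphi:H\to Z$ be a quasi-isometry from a compactly generated locally compact group, with coarse inverse $\bar\varphi$. Put $q_g=\varphi L_g\bar\varphi$ and $b_g=h(q_go)-h(o)\in A$, where $o\in Z$. The modular function is defined by $\lambda_H(Eg)=\Delta_H(g)\lambda_H(E)$ for a left Haar measure $\lambda_H$. The \emph{blocks} of $A$ form the finest partition of $\{1,\dots,n\}$ for which $A=\bigoplus_I A_I$, where $A_I=A\cap\R^I$. A block with $\dim A_I=1$ consists of two indices with negatively proportional weights. We call it a \emph{pair}.

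\begin{mainresult}\label{thm:A}
Let $X_1,\dots,X_n$ be any factors, and let $H$ be a compactly generated locally compact group quasi-isometric to $Z=Z_A(X_1,\dots,X_n)$. Then $H$ is amenable. There are model spaces $X_i'$, with exponents $m_i$, and quasi-isometries $\Psi_i:X_i\to X_i'$ with the following properties.
\begin{enumerate}
\item For a compact normal subgroup $W$, the group $H/W$ acts faithfully and geometrically on $Z'=Z_A(X_1',\dots,X_n')$ with the metric $\max_i m_id_i$. An open normal subgroup $H_0$ of finite index acts by $n$-tuples of isometries. The product of the $\Psi_i$ is at bounded distance from a quasi-isometry $F:Z\to Z'$, and $\sup_{g,p}d(Fq_gp,gFp)<\infty$.
\item For $o'\in Z'$ the limit $\chi(g)=\lim_k h(g^ko')/k$ exists. It restricts to a continuous homomorphism $H_0\to A$ with coarsely dense image, and
\begin{equation}\label{eq:modular}
 \log\Delta_H(g)=-\sum_{i=1}^n m_i\chi_i(g)\qquad(g\in H).
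\end{equation}
Thus $H$ is unimodular if and only if $\sum_i m_i\alpha_i=0$.
\item If no block is a pair, or if the $X_i$ are model spaces, then the $\Psi_i$ are rough isometries preserving heights up to bounded error, and $\chi(g)=\lim_k b_{g^k}/k$. In the second case $X_i'$ has the type and the exponent of $X_i$.
\end{enumerate}
\end{mainresult}

For two model spaces of different exponents one has $H_0=H$, and we recover \cite[Theorem~A]{DN}.

\subsection{Relation to earlier rigidity theorems}
Deng and Ni start from Ferragut's theorem \cite{Fe} that quasi-isometries of $X\hor Y$ are close to product maps. That theorem requires measures on the factors with uniform and unequal growth rates. Most of the present paper proves the following replacement.

\begin{mainresult}\label{thm:B}
Suppose that $Z$ is quasi-isometric to a compactly generated locally compact group, or that no block is a pair. For every $(K,C)$-quasi-isometry $\Phi$ of $Z$ there are a permutation $\sigma$ and quasi-isometries $\Phi_i:X_i\to X_{\sigma i}$ and $\phi_i:\R\to\R$ such that
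\[
 d\big(\Phi(p)_{\sigma i},\Phi_i(p_i)\big)=O(1),\qquad h_{\sigma i}\Phi_i=\phi_ih_i+O(1).
\]
All constants depend only on $K$, $C$ and $Z$.
\end{mainresult}

Factorization was discovered by Eskin, Fisher and Whyte for Sol geometries and Diestel--Leader graphs, with unequal exponents in \cite{EFW1} and equal exponents in \cite{EFW2}. Peng \cite{Pe} treated nondegenerate unimodular split abelian-by-abelian Lie groups of any rank. See \cite{DPT} for higher rank lamplighter groups and \cite{DFX} for SOL-like groups. The recent preprint \cite{OAI} proves that quasi-isometries of every unimodular real-triangulable Lie group respect height, which covers the unimodular products of Heintze spaces. All these results concern homogeneous spaces or spaces of uniform growth.

For inhomogeneous factors the closest result is that of Caplinger and Levitin \cite[Theorem~B]{CL}. They replace a \emph{geometric action} of a finitely generated group on a product of two $\operatorname{CAT}(-\kappa)$ spaces by an action of a finite index subgroup on a product of model spaces. For bushy factors, Theorem~\ref{thm:A} needs only a quasi-isometry. Locally compact envelopes of some of the discrete examples were described by Dymarz \cite{Dy}.

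\subsection{Consequences and limits}
A product $Z$ is quasi-isometric to no compactly generated locally compact group if one of its factors is not quasi-isometric to a model space. The algebraic alternative of \cite{CL} extends to all finitely generated groups quasi-isometric to a product of two factors. These statements are proved in Section~\ref{sec:cons}.

The two standing hypotheses cannot be omitted. If $A$ contains a coordinate axis, then $Z$ may be the product of a regular tree and a group $P$, and so be quasi-isometric to the non-amenable group $F_2\times P$. Without bushiness, a regular tree $T$ occurs as $T\hor\R$. We do not know whether Theorem~\ref{thm:B} holds for every two-factor product that is not quasi-isometric to a group.

\subsection{Two ways to recover the height}
We work in asymptotic cones, where the factors become real trees. Section~\ref{sec:higher} treats blocks of dimension at least two and uses neither a measure nor a group. There, branching forces the sublevel sets of the image heights to have convex components, and convexity forces the heights to be affine.

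For a pair, branching alone does not stop the image of a vertical line from folding. Section~\ref{sec:pairs} excludes folds by counting, with Kolmogorov complexity keeping track of the exponents. This works on the part of a cone where growth is maximal. Haar measure on $H$ then shows that, in a suitable cone, this part is everything.

Several ideas are borrowed. Typical vertical segments in boxes, the use of volume to trap paths, and the comparison of boxes of slowly increasing size come from \cite{EFW1,EFW2}. Volume also excludes folds in \cite{OAI}. The passage from cones to product maps follows \cite{KKL}. Sections~\ref{sec:actions} and~\ref{sec:mod} adapt the boundary closures, the comparison of characters and the Haar computation of \cite{DN}, which rest on \cite{CCMT,Co}.

A \emph{geometric} action is a continuous, proper, cocompact action by isometries. A \emph{rough isometry} is a quasi-isometry with multiplicative constant one.

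\section{Factors and their cones}
\subsection{The factors}
\begin{defn}\label{def:factor}
A \emph{factor} is a proper geodesic Gromov hyperbolic space $X$, with a point $\omega\in\partial X$ and a $1$-Lipschitz function $h$ at bounded distance from minus a Busemann function at $\omega$, such that:
\begin{itemize}
\item every point lies on a \emph{vertical line}, a geodesic $\xi:\R\to X$ with $h(\xi(t))=t$;
\item $X$ is \emph{bushy}: every point is within a fixed distance of all three sides of some ideal triangle.
\end{itemize}
\end{defn}
Tree approximation gives
\begin{equation}\label{eq:dist}
 d(x,y)=2\max_{[x,y]}h-h(x)-h(y)+O(1).
\end{equation}
By bushiness, two descending vertical rays separate near every point. Hence the number of net points at depth $t$ below a point grows at least exponentially in $t$. In a model space it is $\asymp e^{mt}$, where $m$ is the exponent \cite[Definition~2.1 and Lemma~2.4]{DN}. We allow a constant to be added to the height of a model space.

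Given $p\in Z$ and $i$, choose vertical lines through the coordinates of $p$, and fix $e\in A$ with $\alpha_i(e)=1$. Move $p_i$ freely in $X_i$ and slide the other coordinates along their lines, keeping the height in $h(p)+\R e$. This is a uniformly Lipschitz section $X_i\to Z$ through $p$, called a \emph{leaf}. Any two points are joined by a vertical motion followed by $n$ paths in leaves. So the metric of $Z$ is bi-Lipschitz equivalent to its length metric.

\subsection{Cones}
A \emph{cone} is an ultralimit of $(Z,d/r_\nu,o_\nu)$, where $r_\nu\to\infty$ along a nonprincipal ultrafilter on a countable set. Heights are normalized to vanish at the base point. A cone has the form $Z_A(T_1,\dots,T_n)$ with real trees $T_i$. Each point of $T_i$ lies on a vertical line and has infinitely many descending directions. It has one ascending ray, whose points are its \emph{ancestors}. A \emph{limit map} is an ultralimit of $(K,C)$-quasi-isometries of $Z$, for fixed $K,C$. It is a $K$-bi-Lipschitz homeomorphism between two cones. We use three standard facts.
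\begin{itemize}
\item[(C1)] If $h\le t$ on a connected subset of $T_i$, all its points have the same ancestor at height $t$. In particular the diameter of a connected set is at most twice the oscillation of $h$ on it.
\item[(C2)] An ultralimit of rescaled cones is a cone. This applies to a \emph{blow-up} of a cone at a point.
\item[(C3)] \emph{Saturation.} Consider countably many unknown points, each confined to a bounded set, and countably many closed conditions on their heights, their distances and their images under limit maps. If each finite set of conditions can be met with arbitrarily small error, then all can be met exactly. This is the usual diagonal argument.
\end{itemize}

\subsection{From cones to bounded error}
Let $\mathcal P$ be the partition of $\{1,\dots,n\}$ into blocks or into singletons. A limit map $\Phi$ \emph{splits over} $\mathcal P$ if, for some permutation $\sigma$ of $\mathcal P$, the component $\Phi(p)_{\sigma I}$ depends only on $p_I$. Put $d_I=\max_{i\in I}d_i$.

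\begin{lem}\label{lem:cones}
Suppose that every limit map splits over $\mathcal P$. Each $(K,C)$-quasi-isometry $\Phi$ of $Z$ has a permutation $\sigma=\sigma_\Phi$ of $\mathcal P$ such that, for every $\eps>0$,
\begin{equation}\label{eq:sublinear}
 K_1^{-1}d_I(p,q)-\eps d(p,q)-C_\eps\le d_{\sigma I}(\Phi p,\Phi q)\le K_1d_I(p,q)+\eps d(p,q)+C_\eps .
\end{equation}
Here $K_1$ depends only on $K,A$, and $C_\eps$ only on $\eps,K,C,Z$. The map $g\mapsto\sigma_{q_g}$ is a homomorphism with open kernel. If $\mathcal P$ consists of singletons, the conclusion of Theorem~\ref{thm:B} holds.
\end{lem}
\begin{proof}
In a cone any one coordinate can be changed while the others stay fixed. So the inverse of a limit map splits with the inverse permutation. Any change of $p_I$ is realized by a move of proportional length. Hence limit maps satisfy $d_{\sigma I}(\Phi p,\Phi q)\asymp d_I(p,q)$ with a constant $K_1$.

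Arguing by contradiction, we find for each $\eps$ a number $R$ such that, on each ball of radius $r\ge R$, every $(K,C)$-quasi-isometry satisfies these inequalities up to $\eps r$ for some $\sigma$. By bushiness a large ball contains two points at distance comparable to $r$ that differ only in a prescribed coordinate. For small $\eps$ the permutation is therefore unique, and it is the same for balls with nearby centres and radii. So it is independent of the ball, which gives \eqref{eq:sublinear} and the homomorphism property. There is $R_0$ such that, for each bounded set, $q_g$ moves its points by at most $R_0$ when $g$ is close enough to the identity. Hence the kernel is open.

Suppose that $\mathcal P$ consists of singletons. For a leaf $\iota:X_i\to Z$, the map $x\mapsto\Phi(\iota x)_{\sigma i}$ is a quasi-isometric embedding with uniform constants, by \eqref{eq:sublinear}. The maps given by two leaves diverge sublinearly, so they have the same boundary map. Each point is a centre of an ideal triangle, so the two maps are uniformly close. This gives $\Phi_i$, which is coarsely onto because $\Phi$ is. Since $A$ contains no coordinate axis, $\alpha_{\sigma i}$ is a linear combination of the other weights. Moving $p_i$ within its horosphere, with the other coordinates fixed, therefore changes $h_{\sigma i}\Phi_i(p_i)$ by a bounded amount. This gives $\phi_i$, and a coarse inverse of $\Phi$ gives its coarse inverse.
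\end{proof}

\section{Blocks of higher rank}\label{sec:higher}
In this section $\Phi$ is a $K$-bi-Lipschitz limit map.

\subsection{Flats with twins}
Vertical lines $\xi_i\subset T_i$ define a \emph{flat} $F(a)=(\xi_i(a_i))_i$, $a\in A$. Its \emph{profile} is the $K$-Lipschitz map $\phi=h\Phi F:A\to A$. A \emph{twin} of $F$ at $(i,s)$ is a flat with the same profile, obtained by replacing $\xi_i$ with a line that branches off it exactly at height $s$.

\begin{lem}\label{lem:twins}
Suppose that countably many vertical lines and countably many points, called roots, are given in the trees $T_i$. One can choose a vertical line $\xi_v$ through each root $v$ with the following property. For each $s<h(v)$, some line branching off $\xi_v$ at height $s$ can replace $\xi_v$, in every flat formed from the given and chosen lines, without changing the profile.
\end{lem}
\begin{proof}
By saturation it suffices to treat finitely many lines, roots and heights $s$, and to preserve profiles up to $\eps$ on a compact set. This yields all rational $s$, and a second use of saturation yields the other $s$.

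Below each root take a subtree that divides into $N$ branches at each of the specified heights. Choose the lines $\xi_v$ in these subtrees, uniformly and independently. The resulting lists of profiles lie in a compact set of functions independent of $N$. Colour them with $M$ colours of diameter at most $\eps$. Call a choice bad at $(v,s)$ if no line of the subtree branching off $\xi_v$ at $s$ gives the same colour. Fix the other lines and the part of $\xi_v$ above $s$. The bad choices of one colour then lie in a single branch at $s$, so the probability of being bad at $(v,s)$ is at most $M/N$. For large $N$ some choice is nowhere bad.
\end{proof}

If $F'$ is a twin of $F$ at $(i,s)$, put $w_j=\frac12d\big((\Phi F)_j,(\Phi F')_j\big)$. The lowest common ancestor of these two points has height $\phi_j+w_j$. It is unchanged when the points move by less than $w_j$. Thus the $w_j$ are nonnegative $K$-Lipschitz functions with
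\begin{equation}\label{eq:system}
 \phi_j+w_j\text{ locally constant on }\{w_j>0\},\qquad
 K^{-1}(s-\alpha_i)_+\le\max_jw_j\le K(s-\alpha_i)_+ .
\end{equation}
Call any such family a \emph{system at $(i,s)$} for $\phi$. A \emph{twin map} is a $K$-Lipschitz map $\phi:\Omega\to A$ on an open convex set $\Omega\subset A$ that has a system at $(i,s)$ for all $i$ and all $s\in\alpha_i(\Omega)$. By Arzel\`a--Ascoli, every blow-up of a twin map, meaning a limit of maps $y\mapsto(\phi(b+ry)-\phi(b))/r$ as $r\to0$, is a twin map on $A$.

\subsection{The shape of a twin map}
\begin{lem}\label{lem:derivative}
If $\phi$ is differentiable at $a$ and has a system at $(i,\alpha_i(a))$, then $d\phi_j(a)=\lambda\alpha_i$ for some $j$ and some $\lambda\ge1/K$. For a twin map, $j=\sigma_a(i)$ is unique and $\sigma_a$ is a permutation. Moreover one component $U$ of $\{\phi_j<\phi_j(a)\}$ contains $a+ty$ whenever $\alpha_i(y)<0$ and $t>0$ is small. On $U$ one has $w_j=\phi_j(a)-\phi_j$ and $\alpha_i<\alpha_i(a)$.
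\end{lem}
\begin{proof}
Blow up $\phi$ and the system at $a$. By the first condition in \eqref{eq:system}, each nonzero limit of a $w_j$ has the form $(c_j-d\phi_j(a))_+$. It vanishes on $\{\alpha_i\ge0\}$, so $d\phi_j(a)$ is a positive multiple of $\alpha_i$. The lower bound in \eqref{eq:system} gives an index with $\lambda\ge1/K$.

For a twin map, different $i$ require different $j$, so $\sigma_a$ is a well-defined permutation. Only one limit function is then nonzero, and the lower bound gives $c_j=0$. Hence $w_j(a+y)=\lambda(-\alpha_i(y))_++o(|y|)$. The stated points lie in one component $U$ of $\{w_j>0\}$, and $\phi_j+w_j=\phi_j(a)$ there. Since $w_j$ vanishes on $\Omega\cap\partial U$, the set $U$ is a component of $\{\phi_j<\phi_j(a)\}$. The upper bound in \eqref{eq:system} gives $\alpha_i<\alpha_i(a)$ on $U$.
\end{proof}
In particular $d\phi_j\ne0$ almost everywhere, so preimages of null sets under $\phi_j$ are null.

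\begin{lem}\label{lem:convex}
For a twin map, each component $U$ of $\{\phi_j<c\}$ equals $\Omega\cap\bigcap_i\{\alpha_i<\sup_U\alpha_i\}$. In particular it is convex.
\end{lem}
\begin{proof}
Let $p\in U$, and let $q_0$ lie in the stated intersection. Write $U_p(t)$ for the component of $p$ in $\{\phi_j<t\}$. For some $c_0<c$ we have $\alpha_i(q)<\sup_{U_p(c_0)}\alpha_i$ for all $i$ and all $q$ near $q_0$. For almost every such $q$, no weight vanishes on $q-p$, and $\phi$ is differentiable at almost every point of $[p,q]$. Lipschitz functions on a segment preserve null sets. So, for almost every $t>c_0$, the map $\phi$ is differentiable at every point of $[p,q]\cap\{\phi_j=t\}$.

Suppose that $[p,q]$ leaves $U_p(t)$, first at $b$. Then $d\phi_j(b)=\lambda\alpha_i$ with $\alpha_i(q-p)>0$. Lemma~\ref{lem:derivative} gives $\alpha_i<\alpha_i(b)\le\alpha_i(q)$ on $U_p(t)$, contrary to the choice of $c_0$. Hence $\phi_j\le c_0$ on $[p,q]$, and by continuity on $[p,q_0]$. Thus $q_0\in U$.
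\end{proof}

\begin{prop}\label{prop:shape}
Each coordinate of a twin map is a function of a single weight. There is a permutation $\sigma$ of the blocks, preserving their sizes and dimensions, such that $\phi_{\sigma I}$ depends only on $a_I$. This dependence is affine unless $I$ is a pair.
\end{prop}
\begin{proof}
We may take $\Omega$ bounded. Call $j$ \emph{straight} if $\phi_j$ is a function of one weight. Straightness passes to restrictions and blow-ups. If the first assertion fails, take a counterexample with the largest number of straight indices, and let $j$ be an index that is not straight.

For $p$ in a countable dense set, the functions $s_i(t)=\sup_{U_p(t)}\alpha_i$ are monotone. Call $c$ \emph{good} if all those defined near $c$ are differentiable at $c$. Almost every $c$ is good. A \emph{corner} is a point $b\in\Omega\cap\partial U_p(c)$, with $c$ good, at which $\alpha_i(b)=s_i(c)$ for at least two indices $i$.

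\emph{There is a corner.} Suppose not. Let $a$ be a point of differentiability with $\phi_j(a)$ good, and take $i$ and $U$ from Lemma~\ref{lem:derivative}. By Lemma~\ref{lem:convex}, the intersection of $\overline U$ with the section $\Omega\cap\{\alpha_i=\alpha_i(a)\}$ is open and closed in that section. So $\phi_j$ is constant on the section. For each hyperplane direction, consider the essential support of the set of points $a$ that give this direction. These finitely many closed sets cover $\Omega$. They are disjoint, since near a common point we would find two crossing sections with different values of $\phi_j$. Thus one direction occurs almost everywhere and $j$ is straight, a contradiction.

\emph{Blowing up at a corner.} Let $b$ be a corner and let $i$ range over the indices with $\alpha_i(b)=s_i(c)$. Then $s_i'(c)>0$, because $U_p(c+r)$ contains the open ball $B(b,r/K)$ for small $r$. Put $M=\max_i\alpha_i/s_i'(c)$. By Lemma~\ref{lem:convex} the sets $(U_p(c+rt)-b)/r$ converge to $\{M<t\}$. Since $M$ decreases strictly in the direction $p-b$, their boundaries converge to $\{M=t\}$. On $\Omega\cap\partial U_p(c+rt)$ we have $\phi_j=c+rt$. Hence a blow-up $\psi$ at $b$ has $\psi_j=M$.

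Choose a ball on which $M$ has exactly two linear pieces, separated by a hyperplane $R$. The two forms are multiples of distinct weights and both are negative on $p-b$. So they are independent, and $M$ is not constant on $R$. On each half-ball $\psi$ has more straight indices than $\phi$, and hence all its indices are straight there.

Let $L$ be the set of indices $l$ for which $\psi_l$ is not constant on the part of $R$ in the ball. For $l\in L$, on each side $\psi_l$ is a Lipschitz function of a weight that does not vanish on $R$. For $l\notin L$ it is a function of a weight that vanishes on $R$. Blow up again at a point of $R$ where all the one-variable functions with $l\in L$ are differentiable. We obtain a twin map on $A$ whose coordinates $l\in L$ are linear forms $f_l^+$ and $f_l^-$ on the two sides of $R$. By Lemma~\ref{lem:derivative}, each of the families $(f_l^\pm)_{l\in L}$ lists, up to positive factors, exactly the weights that do not vanish on $R$.

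Fix a vector $e$ on the positive side. For $l\in L$ we have $f_l^+|_R=f_l^-|_R\ne0$, so the sublevel sets of the $l$th coordinate are connected. They are therefore convex, which means that $f_l^+(e)\ge f_l^-(e)$. The inequality is strict for $l=j$. This contradicts
\[
 \sum_{l\in L}\frac{f_l^+(e)}{\|f_l^+|_R\|}=\sum_{\alpha_i|_R\ne0}\frac{\alpha_i(e)}{\|\alpha_i|_R\|}=\sum_{l\in L}\frac{f_l^-(e)}{\|f_l^-|_R\|}.
\]

\emph{The blocks.} All indices are now straight. A derivative $D\phi(a_0)$ permutes the weights up to positive factors, so it permutes the blocks. This gives $\sigma$. Every weight $\alpha_i$ is an eigenvector of the transpose of $D\phi(a_0)^{-1}D\phi(a)$, with an eigenvalue that depends only on $\alpha_i(a)$. Eigenspaces are independent, so weights in one block have the same eigenvalue. If the block contains two independent weights, this eigenvalue is a function of each of them separately. It is then constant almost everywhere, and $\phi_{\sigma I}$ is affine.
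\end{proof}

\subsection{From chosen flats to every point}
\begin{prop}\label{prop:blocks}
Every limit map splits over the blocks, by a permutation preserving their sizes and dimensions.
\end{prop}
\begin{proof}
Write the cone as $\mathcal Z_I\times\mathcal Z'$ for a block $I$. Fix $z\in\mathcal Z_I$, $\eps>0$ and a connected finite union $\mathcal F$ of flats of $\mathcal Z'$. Apply Lemma~\ref{lem:twins} with the lines defining $\mathcal F$ as the given lines. As roots take their points of rational height, and the ancestors of the coordinates of $z$ at distance $\eps$. The latter roots give a flat $F_I$ of $\mathcal Z_I$. Let $\Omega_I$ be a small ball about $h(z)$.

Every $z'\in\mathcal F$ is a limit of points that lie on chosen lines strictly below their roots. By Proposition~\ref{prop:shape}, the map $a\mapsto h\Phi(F_I(a),z')$ on $\Omega_I$ is constant outside one block $J$, of the same size and dimension as $I$. By (C1) it is not constant. So $J$ is unique, and by connectedness it is independent of $z'\in\mathcal F$.

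For a flat $F'\subset\mathcal F$, the flat $F_I\times F'$ has twins for all $i\in I$. At a point of differentiability of its profile over $\Omega_I$, Lemma~\ref{lem:derivative} gives $|I|$ different coordinates whose derivatives are multiples of weights in $I$. These must be all the coordinates in $J$. So the $J$-part of the profile does not depend on the second variable. By (C1), $\Phi(F_I(a),\cdot)_J$ is constant on $\mathcal F$.

Let $\eps\to0$. Flats that differ in one line intersect, so every finite subset of $\mathcal Z'$ lies in some $\mathcal F$. Hence $\Phi(z,\cdot)_J$ is constant for some block $J$ of the size and dimension of $I$. There is only one such $J$. Otherwise the image heights on a flat of $\{z\}\times\mathcal Z'$ would lie in a space of smaller dimension. A direction in the kernel of a derivative would then give segments of length $t$ with images of diameter $o(t)$, by (C1). By connectedness $J$ is independent of $z$. Different blocks $I$ give different blocks $J$, since $\Phi(\cdot)_J$ is not constant.
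\end{proof}

\begin{prop}\label{prop:higher}
On a block that is not a pair, every limit map splits over the singletons.
\end{prop}
\begin{proof}
We disregard the other blocks and give $A_I$ a Euclidean norm. If $F$ is the chosen flat for roots $v=(v_l)$, its profile is affine on $\{a:a_l<h(v_l)\text{ for all }l\}$. Denote this affine map by $\phi^v$.

\emph{Moving one root.} We claim that there is $\eps>0$, depending only on $K$ and $A$, with the following property. Suppose that $\tilde v$ is obtained from $v$ by replacing $v_i$ with an ancestor, and that for some $r>0$ and all $l$ the heights of $v_l$ and $\tilde v_l$ lie between $r\|\alpha_l\|$ and $(1+\eps)r\|\alpha_l\|$. Then $\phi=\phi^v$ and $\tilde\phi=\phi^{\tilde v}$ are equal.

Both profiles are affine on the ball $B$ of radius $r$ about $0$. Let $b$ maximize $\alpha_i$ on $\overline B$. Then $\alpha_l(b)<r\|\alpha_l\|$ for $l\ne i$. So the affine formulas also hold on a disc $E$ of radius $\asymp r$ about $b$ in the hyperplane $\{\alpha_i=\alpha_i(b)\}$. On $E$ the two flats $F,\tilde F$ are within $O(\eps r)$ of each other. A weight $\alpha_l$ with $l\ne i$ is either nonconstant on $E$ or a negative multiple of $\alpha_i$. Hence there are a small ball $D\subset B$ near $b$ and points $a^l\in E$ with $\alpha_l\ge\alpha_l(a^l)+\theta r$ on $D$, where $\theta>0$ depends only on $A$.

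Let $\sigma,\tilde\sigma$ be the bijections of Lemma~\ref{lem:derivative} for $\phi,\tilde\phi$. Fix $a\in D$, $l\ne i$ and $j=\sigma l$. By Lemma~\ref{lem:twins}, one line gives twins of both $F$ and $\tilde F$ at $(l,\alpha_l(a))$. Let $w,\tilde w$ be their systems. Lemma~\ref{lem:derivative} gives $w_j(a^l)=\phi_j(a)-\phi_j(a^l)\ge\theta r/K$. For small $\eps$, the two image pairs at $a^l$ thus have the same lowest common ancestor in the $j$th tree. So $\tilde w_j>0$ and $\tilde\phi_j+\tilde w_j=\phi_j(a)$ at $a^l$. On the other hand $\tilde w_j(a)=0$. Along $[a^l,a]$ the affine function $\tilde\phi_j$ therefore rises to $\phi_j(a)$ at the first zero of $\tilde w_j$. Hence $\tilde\phi_j(a)\ge\phi_j(a)$. By symmetry, $\tilde\phi_j=\phi_j$ for $j\notin\{\sigma i,\tilde\sigma i\}$.

If $\sigma i=\tilde\sigma i$, then $\tilde\phi=\phi$, because $A$ contains no coordinate axis. Suppose that $\sigma i\ne\tilde\sigma i$. The function $\phi_{\sigma i}$ is constant on $E$, so $\tilde\phi_{\sigma i}$ varies by $O(\eps r)$ there. Its derivative is at least $1/K$ times a weight, which for small $\eps$ must be proportional to $\alpha_i$. Thus the weights $\alpha_{\sigma i}$ and $\alpha_{\tilde\sigma i}$ are proportional. Also $\tilde\phi-\phi$ gives a nonzero vector of $A$ supported on these two coordinates. They therefore form a block, although the target block is not a pair. This proves the claim.

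\emph{Comparing two points.} Let $p,q$ have the same height, which we take to be $0$. Start with the ancestors of the $p_l$ at heights $r_0\|\alpha_l\|$. Multiply these heights by $1+\eps$ repeatedly, one root at a time, and do the same for $q$. After finitely many steps the two lists of roots coincide. Apply Lemma~\ref{lem:twins} to all these roots at once. By the claim, $h\Phi(p)-h\Phi(q)=O(r_0)$. As $r_0$ is arbitrary, $h\Phi=\phi\circ h$ for some map $\phi$. This map is the profile of every flat, so it is affine, and $d\phi_{\sigma i}$ is a positive multiple of $\alpha_i$.

Suppose finally that $p_i=q_i$. For $l\ne i$ there is a direction with $\alpha_l>0$ and $\alpha_i\le0$. Going out and back in such directions, we can change the other coordinates and join $p$ to $q$ with $h_i\le h_i(p_i)$. By (C1), $\Phi(p)_{\sigma i}=\Phi(q)_{\sigma i}$.
\end{proof}

\section{Pairs without a growth hypothesis}\label{sec:pairs}
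In this section $H$ is quasi-isometric to $Z$. By Proposition~\ref{prop:blocks} and Lemma~\ref{lem:cones}, we may pass to an open subgroup of finite index and assume that every $q_g$ preserves every block. After rescaling factors, each pair has weights $\alpha,-\alpha$. Fix a pair. Write $X\hor Y$ for its component in a cone, so that $X,Y$ are now real trees, and identify it with the slice through the base point. A limit map induces a bi-Lipschitz homeomorphism $X\hor Y\to X'\hor Y'$. We may interchange the names $X'$ and $Y'$.

The \emph{level} $\ell$ of $x\in X$, or of $(x,y)$, is $h(x)$. The level of $y\in Y$ is $-h(y)$. Vertical segments are parametrized by level unless stated otherwise. By (C1), a path with strictly monotone level runs along a vertical segment. A \emph{box} with levels $[s,t]$ has \emph{roots} $x\in X$ of level $t$ and $y\in Y$ of level $s$. It consists of the points whose coordinates descend from the roots.

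A \emph{translation} is a self-map of a cone that is a limit of maps $q_{g_\nu}$. Translations are $K$-bi-Lipschitz for one $K$ and act transitively. A translation that takes one point of the slice into the slice preserves the slice.

\subsection{Complexity and growth}
Since $Z$ is quasi-isometric to $H$, each factor has a net whose $R$-balls contain at most $e^{C(R+1)}$ points. For a point $x=[x_\nu]$ in a limit tree, define
\[
 \beta(x,t)=\lim_{\eps\to0}\lim_\nu\frac1{r_\nu}\log\#\{\text{net points }z:\ d(z,x_\nu)\le(t+\eps)r_\nu,\ h(z)\le h(x_\nu)-(t-\eps)r_\nu\}.
\]
Then $C^{-1}t\le\beta(x,t)\le Ct$, the lower bound coming from bushiness. Write $x^\eps$ for the ancestor of $x$ at distance $\eps$. By \eqref{eq:dist}, limits of the points counted descend from $x^\eps$. So in an ultralimit of rescaled cones, $\beta([x_k],t)=\lim_{\eps\to0}\lim_k\beta(x_k^\eps,t+\eps)$. Consequently upper bounds for $\beta$ valid at all points, and lower bounds valid at given points, pass to such limits.

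Let $\KC(u\mid v)$ be conditional Kolmogorov complexity, in natural logarithmic units, relative to an oracle depending on $\nu$. The oracle lists the nets, the base points, the integer parts of distances and heights, and the $\nu$th terms of the limit maps under discussion, rounded to the nets. We use three facts \cite[Chapter~2]{LV}, whose constants do not depend on the oracle. At most $O(e^k)$ strings $u$ have $\KC(u\mid v)\le k$. An element of a set of size $N$, enumerable from $v$ and $k$ further bits, has complexity at most $\log N+O(k+1)$ given $v$. Finally, by the Kolmogorov--Levin theorem,
\[
 \KC(u,v\mid w)=\KC(v\mid w)+\KC(u\mid v,w)+O\big(\log(2+\KC(u,v\mid w))\big).
\]

For finite tuples $a,c$ of points in the limit trees, represented by net points, put
\[
 \delta(a\mid c)=\lim_\nu\KC(a_\nu\mid c_\nu)/r_\nu .
\]
The bound on balls makes $\delta$ well defined and Lipschitz in each entry. Conditions on $\delta$ are allowed in (C3), by the same diagonal argument. We have
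\begin{equation}\label{eq:chain}
 \delta(a,b\mid c)=\delta(b\mid c)+\delta(a\mid b,c),\qquad 0\le\delta(a\mid b,c)\le\delta(a\mid c).
\end{equation}
Say that $b$ \emph{determines} $a$ over $c$ if $\delta(a\mid b,c)=0$. A point determines its ancestors, and $p$ and $\Phi p$ determine each other. Say that $a,b$ are \emph{independent} over $c$ if $\delta(a\mid b,c)=\delta(a\mid c)$. This relation is symmetric, and
\begin{equation}\label{eq:common}
 \text{if $a,b$ are independent over $c$ and each determines $z$ over $c$, then }\delta(z\mid c)=0 .
\end{equation}
Indeed $\delta(a\mid c)=\delta(a\mid b,c)\le\delta(a\mid z,c)=\delta(a\mid c)-\delta(z\mid c)$.

Part (2) of the next lemma is a version of the copy construction of information theory \cite{ZY}. Its proof uses the enumeration device of \cite{HRSV}.

\begin{lem}\label{lem:complexity}
Let $c,d$ be finite tuples.
\begin{enumerate}
\item The number $\beta(x,t)$ is the maximum of $\delta(x_1\mid x,c)$ over the descendants $x_1$ of $x$ at depth $t$.
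\item Let $a(s)$ be a compact path in a limit tree, starting at an entry of $c$. There is a path $\tilde a(s)$ with the same starting point and the same heights such that $\delta(\tilde a(s)\mid c,d)=\delta(\tilde a(s)\mid c)=\delta(a(s)\mid c)$ for all $s$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), enumerate the set in the definition of $\beta$ to get the upper bound. A set of size $N$ contains an element of conditional complexity at least $\log N-O(1)$, and saturation then gives equality.

For (2), by saturation it suffices to copy a finite tuple $a=(a_l)$ of points of the path, together with its heights, mutual distances and distances to the starting point. Suppress the index $\nu$. Let $S$ be the set of tuples $u$ with the same rounded metric data as $a$ and with
\[
 \KC(u_l\mid c)\le\KC(a_l\mid c),\qquad \KC(u\mid u_l,c)\le\KC(a\mid a_l,c)\qquad\text{for all }l .
\]
This set contains $a$ and is enumerable from $c$ and $O(\log r_\nu)$ bits. So $\log|S|\ge\KC(a\mid c)-O(\log r_\nu)$. Choose $\tilde a\in S$ with $\KC(\tilde a\mid c,d)\ge\log|S|-O(1)$. In the limit,
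\[
 \delta(a\mid c)\le\delta(\tilde a\mid c,d)\le\delta(\tilde a_l\mid c,d)+\delta(a\mid a_l,c).
\]
Hence $\delta(a_l\mid c)\le\delta(\tilde a_l\mid c,d)\le\delta(\tilde a_l\mid c)\le\delta(a_l\mid c)$.
\end{proof}
The function $\beta$ does not depend on the oracle, so each proof below may use its own oracle.

\subsection{A cone of maximal growth}
Call a cone \emph{extremal} if there are $\mu_X,\mu_Y>0$ such that $\beta(\cdot,t)\le\mu_Xt$ on $X$ and $\beta(\cdot,t)\le\mu_Yt$ on $Y$, with equality for all $t$ along both coordinates of some vertical line $\gamma_0$. The function $\log\Delta_H\circ\bar\varphi$ is coarsely Lipschitz on $Z$. It induces a Lipschitz function $\Theta$ on each cone, normalized at the base point.

\begin{lem}\label{lem:extremal}
There is an extremal cone in which $\Theta\circ\gamma_0$ is affine.
\end{lem}
\begin{proof}
Let $\Lambda$ be the supremum of $(\beta(x,t)+\beta(y,t))/t$ over all boxes in all cones, where $x,y$ are the roots and $t$ is the length of the interval of levels. By (C2) it is attained, by a box with levels $[0,1]$. Choose a vertical segment $(\xi,\eta)$ across it with $\delta(\xi(0)\mid x)=\beta(x,1)$ and $\delta(\eta(1)\mid y)=\beta(y,1)$. Put $e_X(s)=\delta(\xi(s)\mid x)$ and $e_Y(s)=\delta(\eta(s)\mid y)$. For $s<t$, \eqref{eq:chain} gives
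\[
 e_X(s)-e_X(t)\le\beta(\xi(t),t-s),\qquad e_Y(t)-e_Y(s)\le\beta(\eta(s),t-s).
\]
The right sides have sum at most $\Lambda(t-s)$. The sum of the left sides is additive in the interval and equals $\Lambda$ on $[0,1]$. So equality holds throughout. Any $x_1\in X$ of level $t$ forms a box with $\eta(s)$, whence $\beta(x_1,t-s)\le e_X(s)-e_X(t)$. The same argument applies in $Y$. Now blow up at an interior point of the segment where $e_X$, $e_Y$ and $\Theta$ are differentiable.
\end{proof}

In an extremal cone, let $X^\circ$ be the set of points $x$ such that $\beta(\cdot,t)=\mu_Xt$, for all $t$, at $x$ and at all its ancestors. Define $Y^\circ$ in the same way. These subtrees meet every level. For $x\in X^\circ$ and any tuple $c$ there is a descending ray $\xi$ from $x$ with
\begin{equation}\label{eq:ray}
 \delta(\xi(s)\mid\xi(t),c)\ge\mu\,(t-s)\qquad(s<t\le\ell(x)),
\end{equation}
where $\mu=\mu_X$. Indeed, take a deep descendant of maximal complexity over $x,c$. By \eqref{eq:chain} and the upper bound on $\beta$, the segment leading to it satisfies \eqref{eq:ray}. Saturation gives a ray, and by \eqref{eq:ray} this ray lies in $X^\circ$. The same holds in $Y^\circ$.

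If $\beta(\cdot,t)\ge\mu t$ on all of $X$, then rays satisfying \eqref{eq:ray} start at every point. To see this, concatenate short steps of maximal complexity and use saturation.

\subsection{Rigidity on the subproduct}
\begin{prop}\label{prop:sub}
Consider an extremal cone with $\mu_X\ge\mu_Y$. Put $S=X^\circ$ and $\mu=\mu_X$. Alternatively, if $\beta(\cdot,t)\ge\mu t$ on $X$ for some $\mu>\mu_Y$, put $S=X$. Every limit map $\Phi$ defined on this cone satisfies $\ell\Phi=\phi\circ\ell$ on $S\hor Y^\circ$, for a bi-Lipschitz homeomorphism $\phi$ of $\R$.
\end{prop}
The target cone need not be extremal.
\begin{proof}
Take a box with roots in $S$ and $Y^\circ$, and a tuple $c$ containing the roots. Call a vertical segment $\gamma=(\xi,\eta)$ across it \emph{generic over $c$} if $\xi$ satisfies \eqref{eq:ray}, if $\delta(\eta(t)\mid\eta(s),c)=\mu_Y(t-s)$ for $s<t$, and if the deepest points of $\xi$ and $\eta$ are independent over $c$. Such segments exist in $S\hor Y^\circ$: choose $\xi$ first, and add its deepest point to $c$ when choosing $\eta$. A subsegment is generic once its roots are added to $c$. Write $\Phi\gamma(s)=(x'(s),y'(s))$ and $\phi=\ell\Phi\gamma$.

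\emph{Generic segments do not fold.} We show that $\phi$ has no interior local extremum, so that it is strictly monotone. Otherwise shorten the segment, translate levels and name the target trees so that $\phi\le\phi(t)$ on $[0,L]$, where $0<t<L$. By (C1), $x'(t)$ is an ancestor of both $x'(0)$ and $x'(L)$. The points $\gamma(0)$ and $\gamma(L)$ are independent over $c$, so $\delta(x'(t)\mid c)=0$ by \eqref{eq:common}. We may add $x'(t)$ to $c$.

Suppose first that $\mu=\mu_Y$, so that $\mu_X=\mu_Y$. Every point $q$ of the box has $\delta(q\mid c)\le\mu L$, and $\mu L=\delta(\gamma(t)\mid c)=\delta(y'(t)\mid c)$. Since $\beta>0$ on $X'$, there are points $x_1$ arbitrarily near $x'(t)$ and at the same level with $\delta(x_1\mid y'(t),c)>0$. Then $q=\Phi^{-1}(x_1,y'(t))$ lies in the box and $\delta(q\mid c)>\mu L$, a contradiction.

Suppose now that $\mu>\mu_Y$. Apply Lemma~\ref{lem:complexity}(2) to the path $x'(s)$, $s\le t$, starting at $x'(t)$, with $d=(\xi(0),\eta(L))$. Denote the copy by $\tilde x(s)$ and put
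\[
 z(s)=\Phi^{-1}(\tilde x(s),y'(s)),\qquad z(t)=\gamma(t).
\]
By (C1), $\phi$ is constant on no interval. So we can choose $s_0<t$ such that $z([s_0,t])$ lies in the box and $\phi(s_0)=\min_{[s_0,t]}\phi<\phi(t)$. Choose $\eps>0$ with $\phi\ge\phi(s_0)$ on $[s_0,t+2\eps]\subset[0,L]$, and put $v=\xi(t+\eps)$. For $s\in[s_0,t]$,
\begin{align*}
 \delta(z(s)\mid v,c)&\ge\delta(y'(s)\mid v,c)+\delta(x'(s)\mid c)\ge\delta(\gamma(s)\mid v,c)\\
 &\ge\mu(t+\eps-s)+\mu_Ys>\mu_Y(t+\eps).
\end{align*}
A point of the box with first coordinate $v$ has complexity at most $\mu_Y(t+\eps)$ over $v,c$. So the first coordinate of $z(s)$ never reaches $v$ and remains a descendant of $v$. Thus $z(s_0)$ determines $v$. By (C1), $y'(s_0)$ is an ancestor of $y'(t+2\eps)$. Hence $\gamma(t+2\eps)$ and $\tilde x(s_0)$ together determine $v$. As $\tilde x(s_0)$ is independent of $d$ over $c$, we get $\delta(v\mid\gamma(t+2\eps),c)=0$. But genericity makes this number at least $\mu\eps$.

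\emph{Complexity fixes the parametrization.} Let $\gamma$ be generic with levels $[a,b]$, and name the target trees so that $\phi$ increases. Then $y'(s)$ is an ancestor of $y'(b)$, so both $\gamma(s)$ and $\gamma(b)$ determine it. These two points are independent over $\eta(s),c$. By \eqref{eq:common}, $\eta(s)$ determines $y'(s)$ over $c$. Likewise $\xi(s)$ determines $x'(s)$. Together, $x'(s)$ and $y'(s)$ determine the independent pair $\xi(s),\eta(s)$. Therefore
\begin{equation}\label{eq:param}
 \delta(x'(s)\mid c)=\delta(\xi(s)\mid c),\qquad\delta(y'(s)\mid c)=\delta(\eta(s)\mid c).
\end{equation}

\emph{Moving one root.} Let $\gamma=(\xi,\eta)$ and $\bar\gamma=(\bar\xi,\eta)$ be generic over $c$, with levels $[a,b]$ and $[a,\bar b]$ containing $[-r,r]$. Suppose that their $X$-roots are within $\eps r$. We claim that $\phi(0)=\bar\phi(0)$ if $\eps$ is small, with a threshold independent of $r$ and $c$.

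The points $y'(b)$ and $\bar y'(\bar b)$ are within $K\eps r$. The first has complexity at least $2\mu_Yr$ over $c$. If $\bar\phi$ were decreasing, \eqref{eq:param} with the target trees interchanged would give $\delta(\bar y'(\bar b)\mid c)=\delta(\bar\xi(\bar b)\mid c)=0$. Since $\delta$ is Lipschitz, $\bar\phi$ must increase. Then $y'(0)$ and $\bar y'(0)$ are ancestors of these two nearby points at distances at least $r/K$. So both lie on the ascending ray from $y'(b)$. By \eqref{eq:param}, $\delta(\cdot\mid c)$ decreases strictly along this ray until it vanishes, and it has the same positive value at the two points. They coincide, which proves the claim. The same argument applies when the $Y$-root moves.

\emph{Comparing two points.} Let $p,q\in S\hor Y^\circ$ have the same level, say $0$. Start with the box whose roots are the ancestors of the coordinates of $p$ at distance $r_0$. Multiply these distances by $1+\eps$ repeatedly, one root at a time, and do the same for $q$. After finitely many steps the two boxes coincide. Let $c$ list all the roots. Choose one ray for each $X$-root, and then one for each $Y$-root, so that all the resulting segments are generic over $c$. The claim gives $\ell\Phi(p)-\ell\Phi(q)=O(r_0)$, and $r_0$ is arbitrary. So $\ell\Phi$ is a function of $\ell$ on $S\hor Y^\circ$. By the first step this function is strictly monotone. Vertical lines of $S\hor Y^\circ$ therefore go to vertical lines, and the function is bi-Lipschitz.
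\end{proof}

\subsection{Using Haar measure to fill out the cone}
\begin{lem}\label{lem:haar}
Let $\gamma_0$ be a vertical line in a cone. For a suitable oracle the following holds. Given $p\in X\hor Y$ and finitely many tuples $c$, there is a translation $G$ with $G\gamma_0(0)=p$ and
\[
 \delta(G\gamma_0(u)\mid c)\ge\delta(p\mid c)+\Theta(\gamma_0(u))-\Theta(\gamma_0(0))
\]
for all these $c$ and all $u\in\R$.
\end{lem}
\begin{proof}
Partition $H$ into countably many Borel cells of bounded diameter, with Haar measures between two positive constants. Through $\varphi$, cells can serve in place of net points. For rational $u$, represent $\gamma_0(u)$ by $k_\nu^u\in H$ and put $g_\nu^u=(k^0_\nu)^{-1}k_\nu^u$. Add to the oracle the cells and the ratios $\lambda_H(P\cap Q(g_\nu^u)^{-1})/\lambda_H(P)$ for cells $P,Q$.

Fix $c$ and $g=g_\nu^u$. The union $E_k$ of the cells of complexity at most $k$ over $c_\nu$ has measure $O(e^k)$. So $E_kg^{-1}$ has measure $O(e^k/\Delta_H(g))$, and it fills a proportion greater than $1/r_\nu$ of at most $O(r_\nu e^k/\Delta_H(g))$ cells. These cells are enumerable from $c_\nu$ and $k$, so their complexity is at most $k-\log\Delta_H(g)+O(\log r_\nu)$. Take
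\[
 k=\big\lfloor\KC(p_\nu\mid c_\nu)+\log\Delta_H(g)-C\log r_\nu\big\rfloor
\]
with $C$ large. The cell of $p_\nu$ is then not one of them. Hence, for all $f$ in that cell outside a proportion $1/r_\nu$, the cell of $fg$ has complexity greater than $k$.

List the countably many pairs $(u,c)$, and choose $f_\nu$ in the cell of $p_\nu$ that works for the first $\lfloor\sqrt{r_\nu}\rfloor$ of them. Let $G$ be the translation defined by $f_\nu(k^0_\nu)^{-1}$. The point $G\gamma_0(u)$ is represented by $f_\nu g^u_\nu$. This proves the inequality for rational $u$, and continuity gives the rest.
\end{proof}

\begin{prop}\label{prop:regular}
Some extremal cone has $X^\circ=X$ and $Y^\circ=Y$.
\end{prop}
\begin{proof}
Take the cone of Lemma~\ref{lem:extremal} and name the trees so that $\mu_X\ge\mu_Y$. Orient $\gamma_0$, with unit speed, so that $\Theta(\gamma_0(u))-\Theta(\gamma_0(0))=\theta u$ with $\theta\ge0$. By Proposition~\ref{prop:sub}, every translate $G\gamma_0$ in the slice is a vertical line.

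\emph{The case $\theta=0$.} Take any box with roots $x,y$ whose levels differ by $t$. Choose $p$ in its top level with $\delta(p\mid x,y)=\beta(y,t)$. The line of Lemma~\ref{lem:haar} through $p$ meets the bottom level at a point of at least this complexity. So $\beta(x,t)\ge\beta(y,t)$, and the reverse inequality follows in the same way. Taking $y\in Y^\circ$, and then $x\in X^\circ$, shows that $\mu_X=\mu_Y$, $X^\circ=X$ and $Y^\circ=Y$.

\emph{A growth gap when $\theta>0$.} Let $p_0$ be the midpoint of a generic segment $(\xi,\eta)$ in $X^\circ\hor Y^\circ$, with levels $[0,L]$ and with $c$ the pair of roots. On its box, $\delta(q\mid c)\le\mu_X(L-\ell(q))+\mu_Y\ell(q)$, with equality at $p_0$. So any point of the box with larger complexity than $p_0$ lies at a lower level.

Let $x$ be near the first coordinate of $p_0$ and let $t$ be small. Put $y_0=\eta(\ell(x)-t)$. Choose a descendant $y$ of $y_0$ at depth $t$ with $\delta(y\mid x,y_0)=\mu_Yt$. Apply Lemma~\ref{lem:haar} to $p=(x,y)$ and the two tuples $c$ and $(x,y_0)$. For a small fixed $u_0>0$ and all $p$ close enough to $p_0$, the point $G\gamma_0(u_0)$ lies in the box and has larger complexity over $c$ than $p_0$. Its level is thus below $\ell(p_0)$, and it differs from $\ell(p)$ by at least $u_0/K$. Hence $G\gamma_0$ descends. It reaches a point $(x_1,y_0)$ at a time $u\ge t/K$, and
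\[
 \beta(x,t)\ge\delta(x_1\mid x,y_0)\ge(\mu_Y+\theta/K)\,t .
\]
Blow up at $p_0$. The new cone is extremal, and this bound holds on all of $X$. From now on we work in that cone, where Proposition~\ref{prop:sub} applies with $S=X$.

\emph{The first factor map is onto.} Let $G$ be a translation of the slice. Name $\{X',Y'\}=\{X,Y\}$ so that its level map $\phi$ on $X\hor Y^\circ$ increases. Two points of $X\hor Y^\circ$ with the same first coordinate are joined in it by going down and up again, and two with the same second coordinate by going up and down. By (C1), $G$ is there a product of injections $G_X:X\to X'$ and $G_Y:Y^\circ\to Y'$.

Let $x_1\in X'$ have level $\phi(s)$. It descends from $G_Xx$ for some $x$ of level $t>s$. Take $y_0\in Y^\circ$ of level $s$ and put $z=(x_1,G_Yy_0)$. Choose a descendant $y\in Y^\circ$ of $y_0$, of level $t$, with $\delta(y\mid y_0,z)=\mu_Y(t-s)$. Consider the preimage of the vertical segment from $G(x,y)$ to $z$. If it stayed at levels at least $s_1>s$, then by (C1) $z$ would determine the ancestor of $y$ at level $s_1$, contrary to the choice of $y$. So it reaches level $s$. At the first such point its second coordinate is $y_0$. The image of that point has level $\phi(s)$ and hence equals $z$. Thus $x_1\in G_X(X)$.

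\emph{Comparing growth.} The bijection $G_X$ respects ancestors. On a bounded range of levels, $x$ and $G_Xx$ determine each other over a fixed deep point of $Y^\circ$. So Lemma~\ref{lem:complexity}(1) gives
\begin{equation}\label{eq:transport}
 \beta(G_Xx,\phi(t)-\phi(s))=\beta(x,t-s)\qquad(s<t=\ell(x)).
\end{equation}
Given $x$, choose $G$ taking some $(x,y)\in X\hor Y^\circ$ into $X^\circ\hor Y^\circ$. Then $G_Xx$ has maximal growth in its tree. By \eqref{eq:transport}, $x$ has maximal growth in its level. So $X=X^\circ$.

Given $y_1\in Y$, choose $G$ taking a point of $X\hor Y^\circ$ to a point with $Y$-coordinate $y_1$. If $X'=Y$, then by \eqref{eq:transport} the growth in $Y$ depends only on the level, so $Y=Y^\circ$. If $X'=X$, then by \eqref{eq:transport} $\phi$ has slope one. Applying $G_Y$ to descendants of maximal complexity gives $\beta(y_1,t)\ge\mu_Yt$. Hence $Y=Y^\circ$.
\end{proof}

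\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Propositions~\ref{prop:blocks} and~\ref{prop:higher} and Lemma~\ref{lem:cones}, it remains to split limit maps on a pair, when $Z$ is quasi-isometric to $H$. Let $r_\nu$ be the scales of the cone in Proposition~\ref{prop:regular}. Every cone with the same scales and ultrafilter is the image of that cone under a limit $G$ of maps $q_{g_\nu}$. Applying Proposition~\ref{prop:sub} to $G$ and $\Phi G$, we see that every limit map $\Phi$ at these scales acts on the levels of the pair by a homeomorphism of $\R$. It is $K$-bi-Lipschitz if $\Phi$ is.

Arguing by contradiction, we find for given $K,C$ a single $r$ with the following property. Under any $(K,C)$-quasi-isometry, an ascending vertical segment of length $r$ in this pair changes the image level by at least $r/2K$ in absolute value. Moreover, two such segments starting within $r$ of each other give the same sign. As $Z$ is connected, the sign depends only on the quasi-isometry.

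It follows that every limit map, at any scales, takes all vertical lines of the pair to vertical lines, with a common orientation. So does its inverse. In $X\hor Y$, two points $p,q$ have the same second coordinate if and only if each ascending vertical ray from either point meets an ascending vertical ray from the other. Descending rays characterize the first coordinate in the same way. Hence the limit map splits.
\end{proof}

\section{Realizing the action on model spaces}\label{sec:actions}
We return to the original group $H$ and the original factors. Theorem~\ref{thm:B} gives a homomorphism $g\mapsto\sigma_g$ to the symmetric group, with open kernel $H_0$. The stabilizer $H_i$ of $i$ has a uniform cobounded quasi-action on $X_i$, with height maps $\phi_{g,i}$. These preserve the ends of $\R$, since otherwise all descending rays would be sent to rays converging to $\omega_i$. In particular $H_i$ fixes $\omega_i$.

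\subsection{Geometric models for the factors}
We use the following structure theorem. A non-elementary hyperbolic locally compact group that fixes a boundary point acts geometrically on a model space, fixing its upper end. This is \cite[Theorem~7.3]{CCMT} and \cite[Propositions~19.8--19.10]{Co}, in the form given in \cite[Lemma~5.2]{DN}. The closure construction below is that of \cite{Fu} and \cite[Proposition~4.1]{DN}.

\begin{lem}\label{lem:model}
The group $H_i$ acts continuously and isometrically on a model space $X_i'$, fixing its upper end $\omega_i'$. There is a coarsely equivariant quasi-isometry $\Psi_i:X_i\to X_i'$ taking $\omega_i$ to $\omega_i'$.
\end{lem}
\begin{proof}
Let $Q$ be the closure of the image of $H_i$ in $\operatorname{Homeo}(\partial X_i)$, and fix $x\in X_i$. By bushiness, a quasi-isometry with given constants is determined by its boundary map up to uniform error. It moves $x$ a bounded amount if its boundary map is near the identity. Conversely, uniform quasi-isometries that move $x$ a bounded amount have a subsequence converging on a net, and their boundary maps then converge uniformly.

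Thus each $f\in Q$ is the boundary map of a uniform quasi-isometry $F_f$, and these form a uniform quasi-action. The sets $\{f:d(F_fx,x)\le R\}$ are relatively compact, and for large $R$ they are neighbourhoods of the identity. So $Q$ is locally compact. The Milnor--\v Svarc argument shows that it is compactly generated and that $f\mapsto F_fx$ is a quasi-isometry.

The structure theorem gives a geometric action of $Q$ on a model space $X_i'$, and the two orbit maps give $\Psi_i$. A non-elementary cobounded action fixes at most one boundary point, so $\Psi_i$ takes $\omega_i$ to $\omega_i'$. Elements of $H_i$ near the identity move the points of any given ball by at most a fixed constant. Their boundary maps are therefore near the identity, and $H_i\to Q$ is continuous.
\end{proof}

\subsection{Straightening the heights}
\begin{lem}\label{lem:straight}
There are end-preserving quasi-isometries $\psi_i$ of $\R$ such that $\psi=(\psi_i)$ maps $A$ coarsely onto $A$ and
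\[
 \psi h(q_gp)=\psi h(p)+\hat b_g+O(1)\qquad(g\in H_0,\ p\in Z)
\]
for some $\hat b_g\in A$. One can take $\psi_i=\mathrm{id}$ unless $i$ lies in a pair with a factor that is not a model space.
\end{lem}
\begin{proof}
Suppose that the block of $i$ is not a pair. It contains a weight independent of $\alpha_i$, and any two weights of a block lie in a common minimal linear relation. So $\alpha_i$ occurs in a minimal relation $\sum c_l\alpha_l=0$ with at least three terms. By minimality, every solution of this equation is the projection of a point of $A$. Set all but three of its coordinates $i,j,k$ to zero, and put $f_l=\phi_{g,l}-\phi_{g,l}(0)$. Then
\[
 c_if_i(a_i)+c_jf_j(a_j)+c_kf_k(a_k)=O(1)\quad\text{whenever}\quad c_ia_i+c_ja_j+c_ka_k=0 .
\]
Taking $a_j=0$ and then $a_k=0$ eliminates $f_k$ and $f_j$, and gives $f_i(s+t)=f_i(s)+f_i(t)+O(1)$. Hence $f_i(t)=\lambda_gt+O(1)$, uniformly in $g$. The map $g\mapsto\lambda_g$ is a bounded homomorphism to the positive reals, so $\lambda_g=1$.

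For a model space, \cite[Lemma~2.6]{DN} says that a self quasi-isometry with height map $\phi$ satisfies $\phi(t)=t+\phi(0)+O(1)$, with an error depending only on the given bounds. This handles a pair of model spaces.

For any other pair $I$, the group $H_0$ has a uniform cobounded quasi-action on the line $A_I$, preserving its ends. The elements of sufficiently large bounded displacement generate $H_0$, and their Cayley graph is equivariantly quasi-isometric to $A_I$. A Busemann function at one end of this graph is a quasi-isometry to $\R$. Each isometry fixing that end changes it by a constant, up to uniform error. Transport this function to $A_I$. Since $A_I$ is a line, it defines both maps $\psi_i$, $i\in I$.
\end{proof}

\subsection{Joining the factor actions}
Apply Lemma~\ref{lem:model} to one index $i$ in each orbit of $H$. For $j$ in that orbit choose $g_j$ with $\sigma_{g_j}j=i$. Let $X_j'$ be a copy of $X_i'$, and let $\Psi_j$ be the factor map of $q_{g_j}$ followed by $\Psi_i$. The induced action of $H$ on $\prod_jX_j'$ is continuous and permutes the factors isometrically. The map $\Psi=(\Psi_j):Z\to\prod_jX_j'$ is coarsely equivariant. Rescaling a model space does not change $m_jd_j$, so the action will remain isometric for $\max_jm_jd_j$ when we rescale the factors.

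\emph{The height units.} We compare characters as in \cite[Lemma~5.4]{DN}. Let $\tau_i:H_0\to\R$ be the height shift on $X_i'$. Its absolute value is the stable translation length. The $i$th coordinate of $\hat b$ is a quasimorphism, bounded by an affine function of displacement in $X_i'$. Its homogenization $B_i$ therefore satisfies $|B_i|\le C|\tau_i|$. If $\tau_i(g)=\tau_i(f)$, then $B_i(g^{-k}f^k)=0$ for all $k$, so $B_i(g)=B_i(f)$. Thus $B_i$ descends to the abelian group $\tau_i(H_0)$, where it is additive and Lipschitz. It follows that $B_i=\lambda_i\tau_i$.

By coboundedness, $\psi_ih_i=\lambda_ih_i\Psi_i+O(1)$. Since $\Psi_i$ preserves the upper end, $\lambda_i>0$. Rescale $X_i'$ so that $\lambda_i=1$. Then
\begin{equation}\label{eq:heights}
 h\Psi=\psi h+O(1).
\end{equation}

\emph{The invariant subspace.} The group $H$ acts affinely on the space $\R^n$ of heights of $\prod_jX_j'$, and $H_0$ acts by translations. By \eqref{eq:heights} and coarse equivariance, every element moves $A$ into a fixed neighbourhood of $A$. So the action descends to $\R^n/A$ and has a bounded orbit there. The subgroup $H_0$ then acts trivially on $\R^n/A$, and the finite quotient has a fixed point. Add constants to the heights so that this point is $0$. Now $H$ preserves $Z'=Z_A(X_1',\dots,X_n')$.

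By \eqref{eq:heights}, a point of $\prod_iX_i$ is near $Z$ if and only if its image is near $Z'$. A bounded vertical correction of $\Psi$ thus gives a coarsely equivariant quasi-isometry $F:Z\to Z'$. The orbit map $H\to Z'$ is a continuous quasi-isometry to a proper space. Hence the action is geometric and its kernel $W$ is compact. This proves Theorem~\ref{thm:A}(1).

\section{Haar measure and the modular character}\label{sec:mod}
Let $P_i$ be the group of isometries of $X_i'$ that fix the upper end, with height character $\tau_i$. By \cite[Proposition~6.2]{DN}, $P_i$ is amenable and $\log\Delta_{P_i}=-m_i\tau_i$. We also use the fact that $\Delta_P|_D=\Delta_D$ whenever $P/D$ carries a nonzero invariant Radon measure \cite[Theorem~2.51]{Fo}. This holds if the closed subgroup $D$ is normal, or if $P$ is amenable and $D$ is cocompact.

\begin{proof}[End of the proof of Theorem~\ref{thm:A}]
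The group $P=\{(g_i)\in\prod_iP_i:(\tau_i(g_i))_i\in A\}$ is closed and normal in the product. So it is amenable and $\log\Delta_P=-\sum_i m_i\tau_i$. It acts properly on $Z'$. Since $H_0/W$ acts faithfully and geometrically on $Z'$ through $P$, it is a closed cocompact subgroup of $P$. Hence $H_0/W$, and so $H$, is amenable, and $\Delta_{H_0/W}$ is the restriction of $\Delta_P$.

On $H_0$ we have $\chi=(\tau_i)_i$, whose image is coarsely dense in $A$ by cocompactness. The modular function is unchanged by passing to an open subgroup or dividing by a compact normal subgroup. This proves \eqref{eq:modular} on $H_0$. Every $g\in H$ has a power $g^N\in H_0$, so $\chi(g)$ exists and equals $\chi(g^N)/N$. The formula for $g$ follows, and with it part (2).

In the cases of part (3), Lemma~\ref{lem:straight} allows $\psi=\mathrm{id}$. By \eqref{eq:heights} each $\Psi_i$ preserves heights up to bounded error, so $\chi(g)=\lim_kb_{g^k}/k$. By the Morse lemma, $\Psi_i$ also preserves the maximal height on a geodesic up to bounded error. Formula \eqref{eq:dist} then shows that it is a rough isometry. If $X_i$ is a model space, counting descendants shows that $X_i$ and $X_i'$ have the same exponent. They have the same type because the three types have as boundary a sphere, a Cantor set, and a connected space that is not locally connected, respectively \cite{Co}.
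\end{proof}

The linear part of the action on heights permutes the coordinates $m_ih_i$ and preserves $A$. For $X\hor Y$ an interchange of the two factors therefore requires $m_X=m_Y$. This is why $H_0=H$ in the setting of \cite{DN}.

\section{Consequences for spaces and discrete groups}\label{sec:cons}
\begin{maincor}\label{cor:C}
\leavevmode
\begin{enumerate}
\item[(a)] If some factor $X_i$ is not quasi-isometric to a model space, then $Z$ is quasi-isometric to no compactly generated locally compact group and to no connected locally finite vertex-transitive graph. This applies when $\partial X_i$ is a Menger curve or a Sierpi\'nski carpet.
\item[(b)] Let $X_1,\dots,X_n$ be model spaces, $n\ge2$. A compactly generated locally compact group quasi-isometric to $X_1\hor\dots\hor X_n$ is amenable, and it is unimodular exactly when all the exponents are equal.
\end{enumerate}
\end{maincor}
\begin{proof}
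A connected locally finite vertex-transitive graph is quasi-isometric to its automorphism group. So (a) follows from Theorem~\ref{thm:A}(1) and the list of model boundaries. For (b), the form $\sum m_ia_i$ vanishes on $\{\sum a_i=0\}$ exactly when the $m_i$ are equal.
\end{proof}

\begin{maincor}\label{cor:D}
Let $\Gamma$ be a finitely generated group quasi-isometric to $X\hor Y$, where $X,Y$ are arbitrary factors. Then $\Gamma$ is amenable and acts geometrically on a horospherical product of two model spaces with equal exponents. If neither punctured boundary $\partial X\setminus\{\omega_X\}$, $\partial Y\setminus\{\omega_Y\}$ is connected, then $\Gamma$ is not finitely presented. Otherwise, up to finite index and a finite normal subgroup, $\Gamma$ is an ascending HNN extension of a finitely generated virtually nilpotent group.
\end{maincor}
\begin{proof}
A discrete group is unimodular, so Theorem~\ref{thm:A} gives the first assertion. The maps $\Psi_i$ identify the punctured boundaries. Caplinger and Levitin \cite[Theorem~A]{CL} prove the stated alternative for finitely generated groups acting geometrically on a horospherical product of two proper geodesically complete $\operatorname{CAT}(-\kappa)$ spaces whose distinguished boundary points are not isolated. Apply their theorem to the action of $H_0/W$ on $X'\hor Y'$, with $H=\Gamma$.
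\end{proof}

\end{document}
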